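\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\ex}{ex}
\allowdisplaybreaks

\title{Largest grid subsets without many cospherical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how many points of $[n]^d$ can be chosen with no $d+2$ of them on a sphere or a hyperplane. For $d\ge3$ and large $n$ the answer is exactly $(d+1)n$, which settles a problem of Brass, Moser, and Pach for large grids. The best previous lower bound was $n-o(n)$, due to Dong and Xu. For $d=2$ the answer is $\frac52n-o(n)$, which settles the Erd\H{o}s--Purdy problem asymptotically. Here the best previous lower bound was $2n-o(n)$, due to Ghosal, Goenka, Grebennikov, Keevash, Kwan, and Pham.
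\end{abstract}

\section{Introduction}

How many points can be placed in the grid $[n]^2$ if no four may lie on a circle or a line? This is the \textsf{no-four-on-a-circle} problem of Erd\H{o}s and Purdy (see \cite[F3]{guy}). Two horizontal pairs with the same perpendicular bisector are concyclic or collinear, and fewer than $2n$ such bisectors exist. This leads to Thiele's upper bound $\frac{5n-3}{2}$ \cite{thiele_thesis,thiele_paper}. The lower bound has developed as follows.
\begin{itemize}
\item Thiele \cite{thiele_thesis,thiele_paper} obtained $n/4$ from a modular parabola.
\item Dong and Xu \cite{DX} obtained $n-o(n)$ from rational curves over $\F_p$. Independently, Ghosal, Goenka, and Keevash \cite{GGK} obtained $7n/12$ by random deletion.
\item Ghosal, Goenka, Grebennikov, Keevash, Kwan, and Pham \cite{six} obtained $2n-o(n)$ from hypergraph matchings. They expected that the constant $2$ can be increased, and reported experiments weakly suggesting a limit strictly between $2$ and $2.5$.
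\end{itemize}
The question makes sense in every dimension.

\begin{problem}[Brass--Moser--Pach {\cite[Section 10.1, Problem 4]{BMP}}]\label{prob}
Determine the largest size of a subset of $[n]^d$ that has at most $d+1$ points on every sphere and every hyperplane.
\end{problem}

Below, a \emph{plane} is a hyperplane of $\R^d$, and a \emph{$j$-flat} is an affine subspace of dimension $j$. Following \cite{DX}, let $\ex([n]^d;p_\square,s_\circ)$ be the largest size of a subset of $[n]^d$ with no $p$ coplanar and no $s$ cospherical points. Write $\ex_\circ([n]^d;\ell)$ when $p=s=\ell$.

Slicing the grid into $n$ planes gives $\ex_\circ([n]^d;d+2)\le(d+1)n$. For $d\ge3$, sublinear lower bounds were found in \cite{thiele_thesis,SW,GGK}, and the best known bound is $n-o(n)$ \cite{DX}. If only planes are forbidden, then $(d+1)n-o(n)$ is attainable \cite{six}. We show that slicing gives the exact answer to Problem~\ref{prob}.

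\begin{theorem}\label{thm:high}
For every $d\ge3$ and all sufficiently large $n$, we have $\ex_\circ([n]^d;d+2)=(d+1)n$.
\end{theorem}

In two dimensions, Thiele's upper bound is asymptotically sharp.

\begin{theorem}\label{thm:two}
We have $\ex_\circ([n]^2;4)=\frac52n-o(n)$.
\end{theorem}

Dong and Xu also proved $\ex([n]^d;(d+1)_\square,(d+2)_\circ)\ge\frac n{d+1}-o(n)$. For $d\ge3$ we remove the factor $d+1$.

\begin{theorem}\label{thm:general}
For every $d\ge3$, we have $\ex([n]^d;(d+1)_\square,(d+2)_\circ)\ge n-o(n)$.
\end{theorem}

\paragraph{Proof overview and organization.}
For $d\ge3$, the obstacle to a random construction is a counting problem. The number of cospherical $(d+2)$-tuples in $[n]^d$ is known to lie between $\Omega(n^{d^2+d-2})$ and $n^{d^2+2d-4+o(1)}+O(n^{d^2+d}\log n)$, and is conjectured to be near the lower bound \cite{GGK}. We do not prove that conjecture. We prove the bound $O(n^{d^2+d-1-\delta})$ for tuples in general position, which makes spheres negligible for a random set of linear size. Spheres with few lattice points are handled through the affine relation among the $d+2$ points. Spheres with many lattice points contain many tuples that are congruent modulo a prime, and this allows an induction on $n$.

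The constructions build on the strategy of \cite{six}: control the few directions with a small normal vector by a hypergraph matching, and control the rest by deletion. We use non-uniform distributions that leave spare room in every direction not parallel to the axes. For $d\ge3$, this room lets the local lemma complete the set exactly, in place of the switchings used for lines in \cite{six}. For $d=2$ we keep the two-stage matching of \cite{six}, but we match blocks of $20$ nearby points instead of single points.

Section~\ref{sec:count} contains the counting theorem, and Section~\ref{sec:tools} the probabilistic tools. Theorems~\ref{thm:high} and~\ref{thm:general} are proved in Section~\ref{sec:high}, and Theorem~\ref{thm:two} in Section~\ref{sec:two}.

\section{Counting the cospherical tuples}\label{sec:count}

Fix $d\ge3$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the maximum norm. Products of vectors, such as $UV$ and $X^2$, are taken coordinatewise. We write $A\lesssim B$ for $A=O(B)$, and $A\la B$ if $A=O_\eta(n^\eta B)$ for every $\eta>0$. Constants may depend on $d$. Besides the divisor bound, we use two standard facts.
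\begin{itemize}
\item (\textsf{lattice}) A lattice $\Gamma\subset\Z^m$ of rank $r$ has a \emph{reduced} basis $h_1,\dots,h_r$, whose lengths $s_1\le\dots\le s_r$ satisfy $s_1\cdots s_r\asymp\det\Gamma$ and $|\sum v_ih_i|\asymp\sum|v_i|s_i$ (see \cite{cassels}). So $\Gamma$ has $\asymp\prod(1+R/s_i)$ points of norm at most $R$. This is $O(R^r/\det\Gamma)$ if $\Gamma$ has $r$ independent vectors of norm $O(R)$. The integer vectors orthogonal to an integer vector $a\ne0$ form a lattice of determinant $|a|/\gcd(a)$. For two independent integer vectors $a,b$, the determinant is $|a\wedge b|/\gcd(a\wedge b)$.
\item (\textsf{circle}) A circle contains $\la1$ integer points of $[-n,n]^d$ \cite[Lemma 3.1]{GGK}.
\end{itemize}

A \emph{$j$-circuit} is an affinely dependent tuple $(x_0,\dots,x_{j+1})$ of integer points, any $j+1$ of which are affinely independent. It is \emph{spherical} if it lies on a sphere, and \emph{pinned} if $x_0=0$ and all $x_i\in[-n,n]^d$. Let $C_j(n)$ count the pinned spherical $j$-circuits, and let $C^*(n)$ count the spherical $d$-circuits in $[n]^d$.

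\begin{theorem}\label{thm:count}
For every $d\ge3$ there is $\delta\in(0,\frac12)$ with the following properties.
\begin{itemize}
\item \emph{(\textsf{affine})} For $1\le j\le d-2$, there are $O(n^{jd})$ pinned $j$-circuits.
\item \emph{(\textsf{flat})} For $3\le j\le d-1$, we have $C_j(n)\lesssim n^{jd-1-\delta}$. If $d=3$, then $C_2(n)\lesssim n^{6-\delta}$.
\item \emph{(\textsf{full})} We have $C^*(n)\lesssim n^{d^2+d-1-\delta}$ and $C_d(n)\lesssim n^{d^2-1-\delta}$.
\end{itemize}
\end{theorem}

A pinned $j$-circuit satisfies a primitive relation $\sum_{i=1}^{j+1}\lambda_ix_i=0$, unique up to sign. The entries of $\lambda$ and their sum are nonzero. We call $\|\lambda\|\lesssim n^j$ the \emph{height}, and let $C_j(n,H)$ count the pinned spherical $j$-circuits with height in $(H/2,H]$.

Let $X_1,\dots,X_d\in\Z^{j+1}$ be the columns of the matrix with rows $x_1,\dots,x_{j+1}$. They lie in $\Lambda_\lambda=\lambda^\perp\cap\Z^{j+1}$ and have rank $j$. So $\Lambda_\lambda$ has $O(n^j/H)$ points of norm $O(n)$, and
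\begin{equation}\label{eq:affine}
\#\{\text{pinned $j$-circuits with height in }(H/2,H]\}\lesssim H^{j+1}(n^j/H)^d=n^{jd}H^{j+1-d}.
\end{equation}
Summing over dyadic $H$ proves \textsf{affine}, which also follows from \cite{katznelson}. A spherical circuit satisfies the further equation
\begin{equation}\label{eq:sphere}
\textstyle\sum_i\lambda_i|x_i|^2=\lambda\cdot(X_1^2+\dots+X_d^2)=0.
\end{equation}
The next two lemmas exploit \eqref{eq:sphere} for small and for moderate heights.

\begin{lemma}\label{lem:small}
There is $c>0$ such that $C_j(n,H)\lesssim n^{jd-1-c}$ whenever $3\le j\le d$ and $H\le n$.
\end{lemma}

\begin{proof}
Call $\lambda\in\Z^4$ \emph{admissible} if $\|\lambda\|\le H$ and its entries and their sum are nonzero. For such $\lambda$, put $\Lambda=\lambda^\perp\cap\Z^4$, $q(U,V)=\lambda\cdot UV$, and $q(U)=q(U,U)$. The form $q$ is nondegenerate on $\R^4$, and $\Lambda$ is the $q$-orthogonal complement of the non-isotropic vector $(1,1,1,1)$. Hence $q$ is nondegenerate on $\Lambda$. For nonzero $U\in\Lambda$, the lattice $\Gamma_U=\{V\in\Lambda:q(U,V)=0\}$ thus has rank $2$. Its determinant $\Delta(\lambda,U)$ is the norm of the vector $\bigl(\lambda_i\lambda_k(U_i-U_k)\bigr)_{i<k}$ divided by the gcd of its entries.

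Take a reduced basis $h_1,h_2,h_3$ of $\Lambda$, so that $s_1s_2s_3\lesssim H\le n$. Put $N_r=\lceil n/s_r\rceil\asymp n/s_r$ and
\[
Z=(v_0+v_1)h_1+v_2h_2+v_3h_3,
\]
where $v_0,v_1\in[N_1]$, $v_2\in[N_2]$, $v_3\in[N_3]$ are independent and uniform. Then $|Z|\lesssim n$, and $Z$ takes each value with probability $O(H/n^3)$. With $e(t)=e^{2\pi it}$, define
\[
S_Y(\alpha)=\E\,e\bigl(\alpha q(Y+Z)\bigr),\qquad I_m(\lambda)=\sup_{Y\in\Z^4}\int_0^1|S_Y(\alpha)|^m\,d\alpha.
\]
Our aim is the following bound, where the sum is over admissible $\lambda$:
\begin{equation}\label{eq:third}
\textstyle\sum_\lambda I_3(\lambda)\lesssim H^3n^{-1-c}.
\end{equation}

There are three ways to split $\{1,2,3,4\}$ into two pairs. Call the split $12|34$ \emph{$K$-good} if $\max(|\lambda_1+\lambda_2|,|\lambda_3+\lambda_4|)\ge K\gcd(\lambda_1+\lambda_2,\lambda_3+\lambda_4)$, and similarly for the other two. Call $\lambda$ \emph{$K$-generic} if at least two splits are $K$-good. Every admissible $\lambda$ is $1$-generic.

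\begin{claim}\label{cl:W}
For $1\le u\lesssim n$ and $K\ge1$, the sum of $1/\Delta(\lambda,U)$ over $K$-generic $\lambda$ and $U\in\Lambda$ with $0<|U|\le u$ is $\la H^2u(1+u/K)$.
\end{claim}

\begin{poc}
Suppose first that some $K$-good split, say $12|34$, has $U_1\ne U_2$ and $U_3\ne U_4$. Put $a=\lambda_1\lambda_2(U_1-U_2)$ and $b=\lambda_3\lambda_4(U_3-U_4)$. Then $1/\Delta\le\gcd(a,b)/\sqrt{|ab|}$. The sum of the right side over $0<|a|,|b|\le2H^2u$ is $\la H^2u$. Given $a$ and $b$, there are $\la1$ choices for $\lambda$, $U_1-U_2$, and $U_3-U_4$. The equation $\lambda\cdot U=0$ then fixes $(\lambda_1+\lambda_2)U_2+(\lambda_3+\lambda_4)U_4$, which leaves $O(1+u/K)$ choices for $U$.

Otherwise three entries of $U$ agree, say $U=(y,y,y,z)$. Here $y\ne z$, since the entries of $\lambda$ have nonzero sum. Write $\lambda'=(\lambda_1,\lambda_2,\lambda_3)$ and $\sigma=\lambda_1+\lambda_2+\lambda_3$. Then $\Delta=|\lambda'|/\gcd(\lambda')$ and $\sigma y=-\lambda_4z$. If $\sigma\ne0$, then $y\ne0$, so each $\lambda'$ admits $\la u$ triples $(y,z,\lambda_4)$; also $\sum_{\lambda'}1/\Delta\lesssim H^2$. If $\sigma=0$, then $z=0$, so there are $O(Hu)$ triples; also $\sum_{\lambda'}1/\Delta\la H$. Each case contributes $\la H^2u$.
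\end{poc}

\begin{claim}\label{cl:second}
We have $\sum_\lambda I_2(\lambda)\la H^4n^{-2}$. Moreover $I_2(\lambda)\lesssim n^{-1/2}$ for every admissible $\lambda$.
\end{claim}

\begin{poc}
The integral defining $I_2$ equals $\P\bigl(q(Y+Z)=q(Y+Z')\bigr)$, where $Z'$ is an independent copy of $Z$. A nondegenerate ternary form cannot vanish on the span of $h_1,h_2$. So the Schwartz--Zippel lemma in $v_1,v_2$ gives $I_2\lesssim1/N_2\lesssim n^{-1/2}$.

For fixed $U=Z-Z'\ne0$, the solutions $Z'$ lie in one coset of $\Gamma_U$. Thus $I_2\lesssim H^2n^{-6}t(\lambda)$. Here $t(\lambda)$ counts the pairs $U,V\in\Lambda$ of norm at most $Cn$ with $q(U,V)=0$, for a large constant $C$.

Call $U\ne0$ \emph{wide} if $\Gamma_U$ has two independent vectors of norm at most $Cn$. A wide $U$ has $O(n^2/\Delta(\lambda,U))$ partners $V$. Among pairs of nonzero vectors neither of which is wide, the lines $\R U$ and $\R V$ determine each other. Two such lines, with primitive generators $U_0$ and $V_0$, give $\lesssim n^2/(|U_0||V_0|)\le n^2(|U_0|^{-2}+|V_0|^{-2})$ pairs. Including also the pairs with a zero vector, we get
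\[
t(\lambda)\lesssim n^2\sum_{U\in\Lambda,\ 0<|U|\le Cn}\bigl(\Delta(\lambda,U)^{-1}+|U|^{-2}\bigr).
\]
There are $\la H^3u^3$ pairs $(\lambda,U)$ with $0<|U|\le u$, because a nonzero product $\lambda_iU_i$ is determined by the other three products. Together with Claim~\ref{cl:W} for $K=1$, this yields $\sum_\lambda t(\lambda)\la n^2(H^2n^2+H^3n)\lesssim H^2n^4$.
\end{poc}

Since $I_3\le I_2$, this proves \eqref{eq:third} when $H\le n^{0.9}$. Assume now that $H>n^{0.9}$, and put $K=n^{1/50}$. Call $\lambda$ \emph{regular} if it is $K$-generic and $s_1s_2\ge K$. Any other $\lambda$ is orthogonal to two independent integer vectors of norm $O(K)$. So there are $O(K^8H^2)$ irregular $\lambda$, and they contribute $O(K^8H^2n^{-1/2})=O(H^3n^{-1.2})$ to \eqref{eq:third}.

\begin{claim}\label{cl:high}
The sum of $I_{1200}(\lambda)$ over regular $\lambda$ is $\la H^4n^{-2}/K$.
\end{claim}

\begin{poc}
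Put $a_r=q(h_1,h_r)$. For $0\le r\le3$, let $t_r$ be the difference of two independent copies of $v_r$. Cauchy--Schwarz (Weyl differencing in $v_0$) gives
\[
|S_Y(\alpha)|^2\le\E_{t_0}\prod_{r=1}^3\bigl|\E_{v_r}e(2\alpha a_rt_0v_r)\bigr|.
\]
A second application gives $|S_Y(\alpha)|^4\le\E\,e(2\alpha a_rt_0t_r)$ for each $r\in[3]$. Multiply the $100$th powers of these three inequalities and integrate. We obtain
\[
I_{1200}\le\P(a_1m_1+a_2m_2+a_3m_3=0),
\]
where the $m_r$ are independent and $m_r$ is a sum of $100$ independent copies of $t_0t_r$.

The product $t_0t_r$ takes each nonzero value with probability $\la1/(N_1N_r)$. It vanishes with probability at most $2/N_r\lesssim1/K$. As $K^{-100}=n^{-2}$, the sum $m_r$ takes each value with probability $\la1/(N_1N_r)$. Put $R=n^2/s_1$. Then $V=\sum m_rh_r$ has norm $O(R)$ and takes each value with probability $\la H/R^3$. The displayed event says that $V\in\Gamma_{h_1}$, and this lattice has $O(R/s_1+R^2/\Delta(\lambda,h_1))$ points of norm $O(R)$. Therefore
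\[
I_{1200}(\lambda)\la\frac{Hs_1}{n^4}+\frac{Hs_1}{n^2\Delta(\lambda,h_1)}.
\]
We have $s_1\lesssim H^{1/3}$. By Claim~\ref{cl:W} with $u\asymp H^{1/3}$, the sum over regular $\lambda$ is $\la H^4n^{-8/3}+H^4n^{-2}(H^{-1/3}+1/K)$.
\end{poc}

Let $\theta=1/1198$. H\"older's inequality gives $I_3\le I_2^{1-\theta}I_{1200}^\theta$. Using H\"older again in $\lambda$, the regular $\lambda$ contribute $\la H^4n^{-2}K^{-\theta}$. This proves \eqref{eq:third}.

Finally, fix a relation $\lambda\in\Z^{j+1}$ of a circuit counted by $C_j(n,H)$. Some four of its entries have nonzero sum: this is clear for $j=3$, and for $j>3$ the entries would otherwise be all equal, hence zero. These four entries form an admissible $\lambda'$. Let $Z_1,Z_2,Z_3$ be independent copies of the corresponding $Z$, viewed as vectors of $\Lambda_\lambda$ supported on the four positions. Whatever their values, each solution of \eqref{eq:sphere} can be written with $X_t=Y_t+Z_t$ for $t\le3$, where $Y_t\in\Lambda_\lambda$ has norm $O(n)$. For fixed $Y_1,Y_2,Y_3,X_4,\dots,X_d$, orthogonality and H\"older's inequality show that \eqref{eq:sphere} holds with probability at most $I_3(\lambda')$. Hence
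\[
C_j(n,H)\lesssim H^{j-3}(n^j/H)^d\textstyle\sum_{\lambda'}I_3(\lambda')\lesssim n^{jd-1-c}H^{j-d}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:mod}
Let $3\le j\le d$ and $H\lesssim n^j$. Consider tuples $(g,\mu,X_1,\dots,X_d)$ in which $H/2<g\le H$, the vector $\mu\in(\Z/g\Z)^j$ has $\gcd(\mu,g)=1$, and the integer vectors $X_t\in[-n,n]^j$ span $\R^j$. The number of these tuples satisfying
\[
\mu\cdot X_1\equiv\dots\equiv\mu\cdot X_d\equiv\mu\cdot(X_1^2+\dots+X_d^2)\equiv0\pmod g
\]
is $\la n^{jd}H^{j+1-d}(1/H+H/n^j)$.
\end{lemma}

\begin{proof}
Fix $g$ and $\mu$ for which a solution exists. The lattice $\{X:\mu\cdot X\equiv0\}$ has $O(n^j/H)$ points in $[-n,n]^j$. Fix $X_3,\dots,X_d$. By Cauchy--Schwarz, the number of pairs $(X_1,X_2)$ is at most the number of pairs $X,X'$ of these points with $\mu\cdot X^2\equiv\mu\cdot X'^2$. Put $U=X-X'$ and $V=X+X'$. Let $E$ count the tuples $(g,\mu,U,V)$ with $g\le H$ and $\|U\|,\|V\|\le2n$ such that $\mu$ annihilates the $j\times3$ matrix $A=(U,V,UV)$ modulo $g$. It suffices to show that
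\begin{equation}\label{eq:E}
E\la n^{2j}H^{j-2}+n^jH^j.
\end{equation}

Suppose $A$ has rank $r\ge1$ and elementary divisors $d_1\mid\dots\mid d_r$. Then $g^{j-r}\prod_i\gcd(g,d_i)$ vectors $\mu$ annihilate it. Summing over $g$ gives $\la H^{j+1-r}D$, where $D=d_1\cdots d_{r-1}$ is the gcd of the minors of order $r-1$. The case $r=0$ contributes $H^{j+1}\lesssim n^jH^j$. There are $O(\sum_{w\ne0,\,\|w\|\le2n}n^2/|w|^2)=O(n^j)$ linearly dependent pairs $U,V$, so $r=1$ contributes $\la n^jH^j$.

For $r=3$, choose three rows on which $U$ and $V$ are independent. Let $w\in\Z^3$ be the primitive normal to these two restrictions. Their cross product is an integer multiple of $w$, so $D\lesssim n^2/|w|$. Each $w$ arises from $O((n^2/|w|)^2)$ pairs of restrictions. Thus $\sum D\lesssim n^{2j-6}\sum_{|w|\lesssim n^2}(n^2/|w|)^3\la n^{2j}$, as required.

For $r=2$, we first show that $\la m^{j+1}$ pairs with $\|U\|,\|V\|\le m\le2n$ have $r\le2$. We may assume that $U,V$ are independent. Then $UV=aU+bV$ for rationals $a,b$ determined by two rows, and $(U_i-b)(V_i-a)=ab$ for all $i$. If $ab\ne0$, the divisor bound leaves $\la1$ choices for each other row, so there are $\la m^4$ pairs. If $a=0$, then $b$ is an entry of $U$, and given $b$ each row has $O(m)$ choices. The case $b=0$ is symmetric. Now $D$ is at most the gcd $e$ of the entries of $U$ and $V$, and dividing by $e$ preserves the rank. So $\sum D\la\sum_ee(n/e)^{j+1}\lesssim n^{3j/2}$. The resulting contribution $n^{3j/2}H^{j-1}$ is the geometric mean of the two terms in \eqref{eq:E}.
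\end{proof}

After permuting $x_1,\dots,x_{j+1}$, a pinned spherical $j$-circuit has height $g=|\lambda_{j+1}|$. Then $g$, the vector $\mu=(\lambda_1,\dots,\lambda_j)\bmod g$, and the columns of $(x_1,\dots,x_j)$ form a tuple as in Lemma~\ref{lem:mod}. Each tuple arises from $O(1)$ circuits.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $\delta_1=c/(2d^2)$, where we may assume $c<1$. Applying Lemma~\ref{lem:small} with $n^{1+\delta_1}$ in place of $n$ gives
\begin{equation}\label{eq:small}
C_j(n,H)\lesssim n^{jd-1-c/2}\qquad(3\le j\le d,\ H\le n^{1+\delta_1}).
\end{equation}

We begin with \textsf{flat}. For $3\le j\le d-2$, it follows from \eqref{eq:small} and \eqref{eq:affine}. Let $j=d-1$, and let $u$ be the primitive normal of the plane spanned by the circuit. Any $j$ of $x_1,\dots,x_{j+1}$ span a parallelepiped whose volume is an integer multiple of $|u|$. With signs, these integers form a multiple of $\lambda$, so $|u|\lesssim n^j/H$. Given $u$, there are $O((n^j/|u|)^j)$ choices for $x_1,\dots,x_j$. In a reduced basis of $u^\perp\cap\Z^d$, the coordinates of $x_{j+1}$ other than the first two have $O(n^{j-2}|u|^{-1+2/j})$ possible values. Each value confines $x_{j+1}$ to a circle. So \textsf{circle} gives
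\begin{equation}\label{eq:rows}
C_j(n,H)\la n^{jd-2}\sum_{|u|\lesssim n^j/H}|u|^{-j-1+2/j}\lesssim n^{jd}H^{-2/j}.
\end{equation}
If $j\ge3$, we use \eqref{eq:small} for $H\le n^{1+\delta_1}$ and Lemma~\ref{lem:mod} for $n^{1+\delta_1}<H\le n^{j-5/4}$. For larger $H$, the bound \eqref{eq:rows} is at most $n^{jd-7/6}$.

If $j=2$ and $d=3$, the nondegenerate ternary form $\lambda\cdot X^2$ does not vanish on $\Lambda_\lambda$. Apply the Schwartz--Zippel lemma in a reduced basis, whose vectors have length $O(H)$. It shows that \eqref{eq:sphere} saves a factor $O(H/n)$ in \eqref{eq:affine}. With \eqref{eq:rows}, we get $C_2(n,H)\la n^6\min(H/n,1/H)\le n^{11/2}$. This proves \textsf{flat}, say with the saving $\delta_2>0$.

We turn to \textsf{full}. Let $\kappa>0$ be small in terms of $d,\delta_1,\delta_2$, and put $P=n^\kappa$ and $K=P^d$. Consider a sphere $\sigma$ containing a $d$-circuit of $[n]^d$, and put $R=|\sigma\cap[n]^d|$. Call $\sigma$ \emph{poor} if $R\le K^2$. Otherwise call it \emph{narrow} if some plane contains at least $R/K$ of its grid points, and \emph{broad} if none does. This division is modelled on \cite{BG}, and Claim~\ref{cl:narrow} adapts an argument from \cite[Section 3]{GGK}. Choosing points one at a time shows the following.
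\begin{itemize}
\item[$(*)$] If $R'$ integer points lie in a $j$-flat and no $(j-1)$-flat contains more than $R'/(2j+2)$ of them, then they form at least $(R'/2)^{j+2}$ $j$-circuits.
\end{itemize}

\begin{claim}\label{cl:poor}
For some $\delta>0$, poor spheres contain $O(n^{d^2+d-1-\delta})$ $d$-circuits in total.
\end{claim}

\begin{poc}
Fix $x_0$ and translate it to the origin. Heights up to $n^{1+\delta_1}$ are covered by \eqref{eq:small}.

Put $H_0=n^{2-1/(2d+2)}$, and let $n^{1+\delta_1}<H\le2H_0$. If $(x_1,\dots,x_d)$ extends to a circuit of height $g=|\lambda_{d+1}|$, then it occurs in Lemma~\ref{lem:mod} with all $\varphi(g)$ unit multiples of $\mu$. So there are $\la n^{d^2}(1/H+H/n^d)$ such tuples. Each determines the sphere, and so has at most $K^2$ extensions on poor spheres. Since $d\ge3$, this is small enough.

Now let the height exceed $H_0$, and let $a|x|^2+b\cdot x=0$ be the primitive equation of $\sigma$. The square matrix with rows $(x_i,|x_i|^2)$, $1\le i\le d+1$, has rank $d$. Its kernels are spanned by the primitive vectors $\lambda$ and $(b,a)$, so its adjugate is a nonzero integer multiple of their outer product. Therefore $|a|\lesssim n^d/H_0$ and $|b|\lesssim n^{d+1}/H_0$. This leaves $O(n^{d^2-3/2})$ spheres, each with at most $K^{2d+2}$ pinned circuits.
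\end{poc}

\begin{claim}\label{cl:narrow}
Narrow spheres contain $O(K^{d+1}n^{d^2+d-1-\delta_2})$ $d$-circuits in total.
\end{claim}

\begin{poc}
Take the least $j$ such that some $j$-flat $F$ contains at least $(2d)^{j+1-d}R/K$ grid points of $\sigma$. Then $j\le d-1$, and $j\ge3$ by \textsf{circle}. By $(*)$, the set $F\cap\sigma$ contains $\gtrsim(R/K)^{j+2}$ $j$-circuits. Let $e$ count the $(d-j)$-tuples of grid points of $\sigma$ that span $\R^d$ together with $F$. Every $d$-circuit contains such a tuple, so $\sigma$ has $O(R^{j+2}e)$ $d$-circuits. A $j$-circuit in $F\cap\sigma$ and such a tuple together determine $\sigma$. Hence the total is $\lesssim K^{d+1}\sum_{j=3}^{d-1}n^dC_j(n)\,n^{d(d-j)}$.
\end{poc}

\begin{claim}\label{cl:broad}
Broad spheres contain $O\bigl(P^{d^2+d-2}(\log n)^2\,C^*(\lceil n/P\rceil)\bigr)$ $d$-circuits in total.
\end{claim}

\begin{poc}
Let $a|x|^2+b\cdot x+a_0=0$ be the primitive equation of $\sigma$. Its coefficients are $n^{O(1)}$. So $\gtrsim P/\log n$ primes $p\in[P,2P]$ do not divide the positive integer $|b|^2-4aa_0$. Fix such a prime.

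The grid points of $\sigma$ occupy at most $2p^{d-1}$ classes modulo $p$. Thus half of them lie in classes that contain at least $R/(4p^{d-1})$ of them. Since $\sigma$ is broad, $(*)$ applies to these classes. So $\sigma$ contains $\gtrsim R^{d+2}P^{1-d^2}$ $d$-circuits whose points are congruent modulo $p$.

Write such a circuit as $x_i=r+py_i$ with $r\in[p]^d$. Then $(y_i)$ is a spherical $d$-circuit in $\{0,\dots,\lceil n/P\rceil-1\}^d$. Its sphere has an integer equation $pa|y|^2+b'\cdot y+a_0'=0$ with $b'=2ar+b$. As $|b'|^2\equiv|b|^2-4aa_0\not\equiv0\pmod p$, the prime $p$ divides the leading coefficient of the primitive equation too. Hence each $(y_i)$ arises for $O(\log n)$ primes, and for each prime from $O(P^d)$ vectors $r$. Double counting gives
\[
\frac P{\log n}\,P^{1-d^2}\sum_{\sigma\text{ broad}}R^{d+2}\lesssim P^d(\log n)\,C^*(\lceil n/P\rceil).\qedhere
\]
\end{poc}

For a small $\delta\in(0,\frac12)$ and $\beta=d^2+d-1-\delta$, the three claims give
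\[
C^*(n)\lesssim n^\beta+P^{d^2+d-2}(\log n)^2\,C^*(\lceil n/P\rceil).
\]
Since $P^{\delta-1}(\log n)^2\to0$, induction on $n$ yields $C^*(n)\lesssim n^\beta$. Finally, translating pinned circuits shows that $n^dC_d(n)\le C^*(3n)$.
\end{proof}

\section{Constructing the matchings}\label{sec:tools}

We use two more standard facts.
\begin{itemize}
\item (\textsf{McDiarmid}) If $Y$ depends on $N$ independent variables and changing one of them changes $Y$ by at most $c$, then $\P(|Y-\E Y|>t)\le2\exp(-2t^2/(Nc^2))$ \cite{mcdiarmid}.
\item (\textsf{Riemann}) Let $F$ be continuous and compactly supported on $\R^m$, and let $L$ be a linear form with $L(\Z^m)=g\Z$, $g\ge1$. Let $L_*F$ be the density of the image of $F\,dx$ under $L$. Then $n^{1-m}\sum_{x\in\Z^m,\,L(x)=c}F(x/n)=g\,(L_*F)(c/n)+o(1)$, uniformly in $c\in g\Z$.
\end{itemize}

The first lemma is a weighted form of the spread matchings in \cite{EGJ,six}, and its random vertex partition comes from \cite{EGJ}. In a hypergraph with edge weights, the \emph{load} of a vertex, or of a pair of vertices, is the total weight of the edges containing it. Repeated edges are allowed.

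\begin{lemma}\label{lem:match}
For all $r,s$ and $\eps\in(0,1)$ there is $\kappa>0$ with the following property. Suppose all edges of a finite hypergraph have between $2$ and $r$ vertices and carry weights $w(e)\ge0$. Suppose that vertices have load at most $1$ and pairs have load at most $\kappa$. Then there is a random matching $M$ such that
\[
\P(e\in M)\ge(1-\eps)w(e),\qquad\P(F\subset M)\le(1+\eps)\prod_{e\in F}w(e)
\]
for every edge $e$ and every set $F$ of at most $s$ edges.
\end{lemma}

\begin{proof}
Put $\eta=\eps/10$. Choose $D$ large, then $m\ge s^2D^s/\eps$, and then $\kappa$ small. Give the vertices independent uniform labels in $[m]$. Independently \emph{activate} each edge $e$ whose vertices have equal labels, with probability $Dw(e)m^{|e|-1}\le1$. So $e$ is active with probability $Dw(e)$. Discard an active edge if it shares two vertices with another active edge, or if one of its vertices is in more than $(1+\eta)D$ active edges.

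Condition on $e$ being active, and on its label. The expected number of other active edges sharing two vertices with $e$ is at most $r^2\kappa Dm^r$. For $v\in e$, the number of active edges meeting $e$ exactly in $v$ has mean at most $D$. Its variance is at most $D+r\kappa D^2m^{2r}\le2D$, since two such edges are independent unless they share a second vertex. By Chebyshev's inequality, $e$ is discarded with probability at most $\eta$.

The Pippenger--Spencer theorem \cite{PS} says that an $r$-uniform hypergraph with codegrees at most $1$ and degrees at most $\Delta$ has chromatic index at most $(1+o(1))\Delta$ as $\Delta\to\infty$. (Regularity is not needed; see \cite[Section 2]{EGJ}.) Padding the edges with new vertices, we can thus properly color the remaining edges with $D'=\lceil(1+2\eta)D\rceil$ colors. For each label choose an independent uniform color. Let $M$ consist of the remaining edges that have the color chosen for their label. Then $\P(e\in M)\ge(1-\eta)Dw(e)/D'\ge(1-\eps)w(e)$.

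For the upper bound, we may assume that $F$ is a matching. Its edges are all active with probability $\prod Dw(e)$. Given this, two of them share a label with probability at most $s^2/m$. So $\P(F\subset M)\le(D^{-|F|}+s^2/m)\prod Dw(e)$, which suffices.
\end{proof}

The second lemma is the local lemma for permutations, as in \cite{ES,LS}. Given disjoint $m$-sets $V_1,\dots,V_d$, a \emph{$d$-matching} is a set of disjoint tuples from $V_1\times\dots\times V_d$.

\begin{lemma}\label{lem:lll}
Let $m$ be large in terms of $b$ and $d$. Let $\mathcal G$ be a family of nonempty $d$-matchings of size at most $b$. Suppose that for every vertex $v$, the sum of $m^{-(d-1)|F|}$ over the $F\in\mathcal G$ covering $v$ is at most $1/(8bd)$. Then some perfect $d$-matching contains no member of $\mathcal G$.
\end{lemma}

\begin{proof}
Let $M$ be a uniform perfect $d$-matching, so that $\P(F\subset M)\le2m^{-(d-1)|F|}$. For $F\in\mathcal G$, the members sharing a vertex with $F$ have total probability at most $1/4$. By the lopsided local lemma \cite{ES}, it suffices to show the following: conditioning on $M$ avoiding some members vertex-disjoint from $F$ does not increase $\P(F\subset M)$.

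Let $F'$ be any $d$-matching with the same vertices in $V_1$ as $F$. Take a permutation $\rho$ preserving each $V_i$ that maps $F$ to $F'$, maps $V(F')\setminus V(F)$ onto $V(F)\setminus V(F')$, and fixes all other vertices, including those of $V_1$. If $F\subset M$, then $F'\subset\rho M$, and every tuple of $\rho M\setminus M$ meets $V(F)$. So $\rho$ preserves the avoidance, and conditionally $F'$ is at least as likely as $F$. The events $F'\subset M$ partition the space and are equally likely without conditioning. The inequality follows.
\end{proof}

The last lemma supplies the spare room mentioned in the introduction. The uniform distribution would not do, since the sum of two of its coordinates has maximum density $1$.

\begin{lemma}\label{lem:copula}
For $d\ge3$, there is a random vector $X\in[0,1]^d$ with uniform coordinates such that $u\cdot X$ has density at most $\min\bigl(\frac d{d+1},\frac2{\|u\|}\bigr)$ for every $u\in\Z^d$ with at least two nonzero entries.
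\end{lemma}

\begin{proof}
For $d=3$, let $X$ be uniform on the inscribed sphere. By Archimedes' theorem, $u\cdot X$ is uniform on an interval of length $|u|\ge\sqrt2$.

For $d\ge4$, we work in $[-\frac12,\frac12]^d$. A \emph{linked} pair of coordinates $(x,y)$ is uniform on the part of the square where exactly one of $|x|,|y|$ exceeds $\frac14$. Both coordinates are uniform, and each has density at most $2$ given the other. The variables $x\pm y$ have density $\psi(t)=4\min(|t|,\frac14,\frac34-|t|)$ on $[-\frac34,\frac34]$. With probability $p$, link the pairs of a uniformly random maximum matching of $[d]$; otherwise link nothing. Given the links, distinct linked pairs and unlinked coordinates are independent, and the latter are uniform. Take $p=\frac{d-1}{d+1}$ for even $d$ and $p=\frac d{d+1}$ for odd $d$. Then each pair is linked with probability $\frac1{d+1}$.

The bound $2/\|u\|$ is immediate, and it settles the case $\|u\|\ge3$. If $u=\pm e_i\pm e_j$, the density at $t\in[-1,1]$ is at most $\bigl(d(1-|t|)+4|t|\bigr)/(d+1)\le d/(d+1)$. For the remaining $u$, fix the links.
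\begin{itemize}
\item If $\|u\|=2$, then $u\cdot X$ has an independent summand of the form $2x$, $2x+2y$, or $2x+y$, up to signs, with $(x,y)$ linked in the last two cases. The first two have density at most $\frac12$. The density of $2x+y$ at $t$ is $\frac12\P(|t-y'|\le\frac12)+\frac12\P(\frac12\le|t-y''|\le1)$, where $y'$ is uniform on $\pm[\frac14,\frac12]$ and $y''$ on $[-\frac14,\frac14]$. The second probability is $0$ for $|t|\le\frac14$, and the first is at most $\frac12$ for $|t|\ge\frac14$. So this density is at most $\frac34$.
\item If $\|u\|=1$, then $u$ has at least three nonzero entries. So $u\cdot X$ has an independent summand that is a sum of three uniform variables, of one uniform variable and one of density $\psi$, or of two of density $\psi$. The maximum densities are $\frac34$, $\frac34$, and $\int\psi^2=\frac56$.
\end{itemize}
Thus the density is at most $\frac34$ without links and at most $\frac56$ with them. The mixture has density at most $\frac34+\frac p{12}$. This equals $\frac45$ for $d=4$, and is below $\frac56\le\frac d{d+1}$ for $d\ge5$.
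\end{proof}

\section{Proofs of Theorems \ref{thm:high} and \ref{thm:general}}\label{sec:high}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Put $k=d+1$. Choose $\gamma>0$ small in terms of $d$, and put $T_1=\gamma^{-3k^2}$ and $\eps=\gamma^2/T_1$. Then choose $T>T_1$ large, and finally $n$ large. Implied constants depend only on $d$, unless a subscript says otherwise.

The letter $u$ denotes the primitive normal of a plane $\Pi$. The planes $x_i=c$ are called \emph{axis planes}. If $\|u\|\le n$, then $O(n\|u\|)$ planes with normal $u$ contain grid points, and by \textsf{lattice} each contains $O(n^{d-1}/\|u\|)$ of them.

Let $\cK$ consist of the following subsets of $[n]^d$:
\begin{itemize}
\item the $j$-circuits with $1\le j\le d-2$;
\item the spherical $(d-1)$-circuits and $d$-circuits;
\item the $(d+2)$-sets that span a plane with $\|u\|>n$.
\end{itemize}
A grid point lies in $\lesssim\sum_{\|u\|>n}(n^{d-1}/|u|)^{d+1}\lesssim n^{d^2-2}$ sets of the last kind. With Theorem~\ref{thm:count}, we get that
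\begin{equation}\label{eq:rare}
\text{each grid point lies in $O(n^{(d-1)(r-1)-\delta})$ members of $\cK$ of size $r$.}
\end{equation}
It suffices to find $kn$ points that contain no member of $\cK$ and have at most $k$ points on each plane with $\|u\|\le n$. Indeed, any $d$ of them are then affinely independent. So $d+2$ coplanar points would span their plane, and $d+2$ cospherical points would contain a spherical $(d-1)$-circuit or $d$-circuit.

\medskip\noindent\textbf{An almost complete set.}
Give a plane with $\|u\|\le T$ \emph{capacity} $k$ if it is an axis plane, $k-1$ if it is another plane with $\|u\|<2k$, and $1$ if $\|u\|\ge2k$. Take $X$ from Lemma~\ref{lem:copula}, and an independent $Y$ with a smooth density compactly supported in $(0,1)^d$. Let $f$ be the density of $(1-\eps)X+\eps Y$, and put
\[
w(x)=(1-2\eps)k\,n^{1-d}f(x/n)=O_\eps(n^{1-d}).
\]
The total weight is $(1-2\eps+o(1))kn$. By \textsf{Riemann} and Lemma~\ref{lem:copula}, no plane with $\|u\|\le T$ has weight above its capacity.

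Form a hypergraph whose vertices are the grid points and, for each of these planes, as many copies as its capacity. An edge consists of a point $x$ and one copy of each such plane through $x$. Divide $w(x)$ equally among the edges containing $x$. Vertices have load at most $1$, and pairs have load $O_\eps(1/n)$. Put $s'=\lceil2/\delta\rceil$. Lemma~\ref{lem:match} gives a random set $S_0\subset[n]^d$ that respects all capacities and satisfies
\begin{equation}\label{eq:spread}
\E(kn-|S_0|)\lesssim\eps n,\qquad\P(F\subset S_0)=O_\eps(n^{-(d-1)|F|})\quad\text{for }|F|\le ks'.
\end{equation}

\medskip\noindent\textbf{Cleaning.}
For $A\subset[n]^d$ and an axis plane $\Pi$, define
\[
g(A,\Pi)=\sum_{\substack{K\in\cK,\ K\supset A\\(K\setminus A)\cap\Pi\ne\emptyset}}n^{-(d-1)|K\setminus A|},\qquad G_\Pi(S)=\sum_{A\subset S}g(A,\Pi).
\]
By \eqref{eq:rare},
\begin{equation}\label{eq:g}
\textstyle\sum_{A\subset[n]^d}g(A,\Pi)\,n^{-(d-1)|A|}\lesssim n^{-\delta}.
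\end{equation}
Obtain $S_1$ from $S_0$ by deleting
\begin{itemize}
\item the points of every member of $\cK$ contained in $S_0$;
\item the points of every plane with $T<\|u\|\le n$ that has more than $k$ points of $S_0$;
\item every point $y$ with $\sum_\Pi\sum_{y\in A\subset S_0}g(A,\Pi)>n^{-\delta/2}$.
\end{itemize}
By \eqref{eq:rare}--\eqref{eq:g}, the expected numbers of deleted points are $O_\eps(n^{1-\delta})$, $O_\eps(n\sum_{\|u\|>T}\|u\|^{-k})=O_\eps(n/T)$, and $O_\eps(n^{1-\delta/2})$. So $\E(kn-|S_1|)\lesssim\eps n$. The third deletion follows an idea of R\"odl and Ruci\'nski \cite{RR}, and gives a bound that holds on every axis plane.

\begin{claim}\label{cl:axis}
With probability $1-o(1)$, we have $G_\Pi(S_1)\le n^{-\delta/4}$ for every axis plane $\Pi$.
\end{claim}

\begin{poc}
Consider the sum of $\prod_ig(A_i,\Pi)$ over $s'$-tuples of disjoint nonempty sets $A_i\subset S_0$. By \eqref{eq:spread} and \eqref{eq:g}, its expectation is $O_\eps(n^{-\delta s'})$. We have $g(\emptyset,\Pi)\lesssim n^{-\delta}$, and the sets containing a given point of $S_1$ contribute at most $n^{-\delta/2}$ to $G_\Pi(S_1)$. So if $G_\Pi(S_1)>n^{-\delta/4}$, choosing the $A_i$ in turn shows that the sum is at least $(n^{-\delta/4}/2)^{s'}$. This has probability $O_\eps(n^{-3/2})$, and there are $dn$ axis planes.
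\end{poc}

Let $N_a(u)$ count the planes with normal $u$ that contain a grid point and at least $a$ points of $S_0$. Let $u^{(i)}\in\Z^{d-1}$ be obtained by deleting the $i$th entry of $u$ and dividing by the gcd. Put
\[
\Xi=\sum_{T_1<\|u\|\le n}\ \sum_{a=0}^k\ \sum_{i=1}^d\frac{N_a(u)\,\|u\|^{a-k}}{n\,\|u^{(i)}\|}.
\]
For $T_1<\|u\|\le T$ the capacity is $1$, so $N_a(u)\lesssim n\|u\|^{1-a}$. For $\|u\|>T$, \eqref{eq:spread} gives $\E N_a(u)=O_\eps(n\|u\|^{1-a})$. Moreover, for $t\ge2$,
\[
\sum_{t<\|u\|\le2t}\frac{\|u\|^{-d}}{\|u^{(i)}\|}\lesssim t^{1-d}\sum_{e\le2t}(t/e)^{d-2}\lesssim t^{-1/2}.
\]
Hence $\E\,\Xi\lesssim T_1^{-1/2}+O_\eps(T^{-1/2})\lesssim T_1^{-1/2}$. By Markov's inequality, we can fix $S_0$ so that Claim~\ref{cl:axis} holds, $kn-|S_1|\lesssim\eps n$, and $\Xi\lesssim T_1^{-1/2}$.

\medskip\noindent\textbf{Making the vacancies random.}
\emph{Release} each point of $S_1$ independently with probability $\gamma$, and let $S$ be the set of remaining points. With probability $1-o(1)$, we have $m:=kn-|S|\asymp\gamma n$. Let $V_i$ consist of $k-|S\cap\{x_i=c\}|$ \emph{slots} of value $c$, for each $c\in[n]$. Then $|V_i|=m$. A tuple in $V_1\times\dots\times V_d$ represents a grid point, and each point is represented by at most $k^d$ tuples. Let $\ell(\Pi)$ be $m^{1-d}$ times the number of tuples on $\Pi$.

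\begin{claim}\label{cl:load}
With probability $1-o(1)$, we have $\ell(\Pi)\lesssim\gamma/\|u\|$ for every non-axis plane with $\|u\|\le T_1$.
\end{claim}

\begin{poc}
Since $u$ has two nonzero entries, each slot is in $O(m^{d-2})$ tuples on $\Pi$. So the $O(\eps n)$ slots that were already vacant in $S_1$ contribute $O(\eps/\gamma)=O(\gamma/T_1)$ to $\ell(\Pi)$.

The other tuples correspond to sequences $(y^1,\dots,y^d)$ of released points with $(y^1_1,\dots,y^d_d)\in\Pi$. In $S_1^d$ there are $O(n^{d-1}/\|u\|)$ such sequences, and $O(n^{d-2})$ of them contain a given point. Only $O(n^{d-2})$ have $y^i=y^j$ for some $i\ne j$. This is clear if $u$ has a nonzero entry outside $\{i,j\}$; otherwise $y^i$ is one of at most $k$ points of $S_1\cap\Pi$. Hence the expected number of released sequences is $O(\gamma^dn^{d-1}/\|u\|)$. Now apply \textsf{McDiarmid} and a union bound.
\end{poc}

\noindent\textbf{Completion.}
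Fix such an $S$. Let $\mathcal G$ consist of the $d$-matchings of the following types:
\begin{enumerate}
\item one tuple representing a point of $S$, or two tuples representing the same point;
\item tuples representing distinct points that, together with some subset of $S$, form a member of $\cK$;
\item $k+1-a$ tuples on a non-axis plane with $\|u\|\le n$ that contains exactly $a$ points of $S$.
\end{enumerate}
These are nonempty and have size at most $k+1$. A perfect $d$-matching that contains none of them extends $S$ to the required set of $kn$ points. It remains to bound the sum in Lemma~\ref{lem:lll} at a slot $v\in V_i$, say of value $c$.

The first type contributes $O_\gamma(n^{1-d})$. The second contributes $O_\gamma(G_{\{x_i=c\}}(S_1))=o(1)$. For the third, let $p(\Pi)$ be $m^{1-d}$ times the number of tuples on $\Pi$ that contain $v$. The contribution is at most
\[
\textstyle\sum_\Pi p(\Pi)\,\ell(\Pi)^{k-|S\cap\Pi|}.
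\]
For each $u$, the values $p(\Pi)$ sum to $1$. We distinguish three ranges.
\begin{itemize}
\item If $\|u\|<2k$, then the exponent is at least $1$. By Claim~\ref{cl:load}, these planes contribute $O(\gamma)$.
\item If $2k\le\|u\|\le T_1$, then the exponent is at least $d$. These planes contribute $\lesssim\sum_u(\gamma/\|u\|)^d\lesssim\gamma^d\log T_1\lesssim\gamma$.
\item If $T_1<\|u\|\le n$, then counting all grid points gives $\ell(\Pi)\lesssim\gamma^{1-d}/\|u\|$ and $p(\Pi)\lesssim\gamma^{1-d}/(n\|u^{(i)}\|)$. These planes contribute $\lesssim\gamma^{-k^2}\Xi\lesssim\gamma$.
\end{itemize}
The total is $O(\gamma)+o(1)$. For small $\gamma$, Lemma~\ref{lem:lll} applies and completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Take a prime $p>n$ with $p=n+o(n)$. Any $d+1$ points of the moment curve $\{(1:t:\dots:t^d):t\in\F_p\}$ are projectively independent. Apply a uniformly random element of $\mathrm{PGL}_{d+1}(\F_p)$ to this curve. Let $S$ consist of those $x\in[n]^d$ for which $(1:x)$ lies in the image. Then $\E|S|=n-o(n)$, and no $d+1$ points of $S$ are coplanar. So any $d+2$ cospherical points of $S$ form a $d$-circuit.

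A projective map is determined by the images of $d+2$ points of the curve, and the group has order $\asymp p^{d^2+2d}$. By Theorem~\ref{thm:count}, the expected number of spherical $d$-circuits in $S$ is $\lesssim p^{d+2}C^*(n)/p^{d^2+2d}\lesssim n^{1-\delta}$. Delete one point from each.
\end{proof}

\section{Proof of Theorem \ref{thm:two}}\label{sec:two}

We need the following result of Huxley and Konyagin \cite{HK}, in the form given in \cite[Section 4]{GGK}; see also \cite[Lemma 5.1]{GG}. Rectangles count as isosceles trapezoids.

\begin{theorem}\label{thm:HK}
For every $\eta>0$, the grid $[n]^2$ contains $O_\eta(n^{4+18/29+\eta})$ cyclic quadrilaterals that are not isosceles trapezoids.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
The upper bound is Thiele's. For the lower bound, fix a small $\eps>0$, then a large $T$, and let $n\to\infty$. Constants in $O(\cdot)$ may depend on $\eps$ and $T$. Those in $O_\eps(\cdot)$ depend only on $\eps$, and those in $\lesssim$ are absolute.

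A \emph{direction} is a primitive vector $v\in\Z^2$, taken up to sign. Call it \emph{short} if $|v|^2\in\{2,5\}$, and \emph{medium} if $\sqrt{10}\le|v|\le T$. Lines are called short or medium according to their direction. Every direction with $|v|\le T$ is short, medium, or parallel to an axis.

\medskip\noindent\textbf{Sites.}
Let $X\in[0,1]^2$ be the projection of a uniform point of the sphere inscribed in $[0,1]^3$. Then $v\cdot X$ is uniform on an interval of length $|v|$. Let $\phi$ be a smooth probability density compactly supported in $(0,\eps)$. Let $z=(z_1,z_2)$ have density $\Phi(z)=\phi(z_1)\phi(z_2)$.

For short $v$, put $m_v(z)=\int\Phi(z+jv)\,dj$. Let $(z,j)$ have joint density $\Phi(z)\Phi(z+jv)/m_v(z)$, and put $\zeta_v=v\cdot(2z+jv)$. Since $\int\Phi/m_v<\infty$, dominated convergence shows that $\zeta_v$ has a continuous density.

Choose a random \emph{site} $a$ in a finite set $\mathcal A\subset[0,1-\eps]^2$, independent of $(z,j)$, such that
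\begin{itemize}
\item (\textsf{line}) $v\cdot(a+z)$ has density at most $(1+2\eps)/|v|$ for every $v\ne0$;
\item (\textsf{sum}) $2a_i+z_1+z_2$ has density at most $(1+2\eps)/2$ for $i=1,2$;
\item (\textsf{pair}) $2v\cdot a+\zeta_v$ has density at most $(1+2\eps)/(2|v|)$ for every short $v$.
\end{itemize}
These bounds hold for $a=(1-\eps)X$, even with $(1-\eps)^{-1}$ in place of $1+2\eps$. Under finer and finer discretization, the densities of $a+z$, $2a_i+z_1+z_2$, and $2v\cdot a+\zeta_v$ converge uniformly. So a suitable finite choice exists, and it depends only on $\eps$.

\medskip\noindent\textbf{Blocks.}
Let $B$ be the bipartite graph on two copies of $\Z/8\Z$ in which $ij$ is an edge if $j-i\in\{0,1,3\}$, except when $i=j\in\{0,1,2,3\}$. It has $20$ edges and no $4$-cycle. On each side, four vertices have degree $2$ and four have degree $3$.

A \emph{block} $e$ consists of a site $a$ and integers $x_0,\dots,x_7,y_0,\dots,y_7\in[n]$. Its \emph{points} are the $(x_i,y_j)$ with $ij\in E(B)$. Its \emph{resources} are
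\begin{itemize}
\item its $8$ columns and $8$ rows;
\item the $16$ sums $x_i+x_{i'}$ where $i,i'$ have a common neighbor, and the $16$ analogous sums $y_j+y_{j'}$, regarded as two further kinds of resource;
\item the short and medium lines through each of its points.
\end{itemize}
Each resource records the value of a linear form in the $16$ coordinates, and no two of these forms are proportional. We omit the blocks in which two resources coincide. Put $\theta=(1-3\eps)/16$ and
\[
w(e)=\theta n^{-15}\,\P(a)\prod_i\phi(x_i/n-a_1)\prod_j\phi(y_j/n-a_2).
\]
The total weight is $(1+o(1))\theta n$. Blocks satisfying $r$ given independent linear equations have total weight $O_\eps(n^{1-r})$. In particular, pairs of resources have load $O(1/n)$. Also, any $r\le4$ edges of $B$ cover at least $r+1$ vertices, so
\begin{equation}\label{eq:block}
\text{the blocks containing $r$ given points have total weight $O_\eps(n^{-r})$}\qquad(1\le r\le4).
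\end{equation}

Put $W_a(p)=20\theta n^{-1}\P(a)\Phi(p/n-a)$, and $W_a(\ell)=\sum_{p\in\ell}W_a(p)$ for a line $\ell$. The blocks at site $a$ containing $p$ have weight at most $(1+o(1))W_a(p)$. By \textsf{Riemann}, \textsf{line}, and \textsf{sum}, each row, column, or sum has load at most $(1-\eps)/2$. Likewise, a line $\ell$ in direction $v$ with $|v|\le T$ has $\sum_aW_a(\ell)\le5/(4|v|)$. This is below $0.4$ for medium lines, and below $0.89$ for short lines.

\medskip\noindent\textbf{Labels.}
Put $\beta=1/(10|\mathcal A|)$, and label the resources independently. Each short line $\ell$ receives a site, where the site $a$ has probability $\pi_a(\ell)\ge W_a(\ell)+\beta$. Every other resource receives a uniform label in $\{1,2\}$.

For $\sigma\in\{1,2\}$, a block at site $a$ is \emph{$\sigma$-eligible} if its short lines have label $a$ and its other resources have label $\sigma$. Put $w_\sigma(e)=w(e)/\P(e\text{ is $\sigma$-eligible})$ if $e$ is $\sigma$-eligible, and $w_\sigma(e)=0$ otherwise. Let $W_\sigma(p)=O(1/n)$ be the $w_\sigma$-weight of the blocks containing $p$; it is $0$ off the grid.

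A \emph{mirror} is a line $b=\{x:2v\cdot x=c\}$ meeting $[1,n]^2$, with $v$ short and $c\in\Z$. There are $\lesssim n$ mirrors, and they include the perpendicular bisector of any two grid points on a short line. Let $R_b$ be the reflection in $b$, and put $\mu(b)=\sum_qW_1(q)W_2(R_bq)$.

\begin{claim}\label{cl:labels}
With probability $1-o(1)$, each $w_\sigma$ has total weight $(1+o(1))\theta n$ and gives every resource load at most $1$, and $\mu(b)\le0.9$ for every mirror $b$.
\end{claim}

\begin{poc}
There are $O(n)$ labels. Changing one changes each total weight by $O(1)$. It changes the load of any other resource, and each $\mu(b)$, by $O(1/n)$. By \textsf{McDiarmid}, it suffices to estimate expectations.

We have $\E w_\sigma(e)=w(e)$. Given its own label $a$, a short line has expected load at most $(1+o(1))W_a(\ell)/\pi_a(\ell)\le1-\beta+o(1)$. Given its own label, any other resource has expected load at most $1-\eps$.

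Now consider $\mu(b)$, where $b=\{2v\cdot x=c\}$. Blocks $e\ni q$ and $f\ni R_bq$ share the line $\ell_q$ through $q$ in direction $v$. Suppose they share another resource. Either its form on $f$ is independent of the coordinates of $R_bq$, or it is a line through $R_bq$ not parallel to $v$. In the first case, $f$ satisfies an extra independent equation. In the second case that line contains a point of $e$. This is a nontrivial equation on $e$, because $R_b$ does not preserve the linear form defining the line. So such pairs contribute $O(1/n)$, and
\[
\E\mu(b)\le(1+o(1))\sum_a\sum_q\frac{W_a(q)W_a(R_bq)}{W_a(\ell_q)+\beta}+o(1).
\]
Write $R_bq=q+jv$ with $j\in\Z$. The inner sum runs over the $(q,j)\in\Z^3$ with $v\cdot(2q+jv)=c$, and this form has image $\Z$ or $2\Z$. Also $W_a(\ell_q)=20\theta\,\P(a)\,m_v(q/n-a)+o(1)$. Apply \textsf{Riemann}, drop $\beta$ from the denominator, and use \textsf{pair}. We obtain
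\[
\E\mu(b)\le2\cdot20\theta\cdot\frac{1+2\eps}{2|v|}+o(1)<0.89.\qedhere
\]
\end{poc}

\noindent\textbf{The first stage.}
Suppose the labels satisfy Claim~\ref{cl:labels}. Apply Lemma~\ref{lem:match} with $s=10$, taking the resources as vertices, the blocks as edges, and $w_1$ as weights. Let $M_1$ be the resulting matching and $S_1$ its set of points. Each short line contains at most one point of $S_1$.

\begin{claim}\label{cl:sparse}
With probability $1-o(1)$, every line contains at most $\sqrt n$ points of $S_1$, and $|R_bS_1\cap R_{b'}S_1|\le\sqrt n$ for all non-parallel mirrors $b,b'$.
\end{claim}

\begin{poc}
The blocks with a point on a given line have total weight $O(1)$. So the expected number of $10$-tuples of distinct such blocks in $M_1$ is $O(1)$. More than $\sqrt n$ points on the line would give $\Omega(n^5)$ such tuples. Take a union bound over the $O(n^4)$ lines through two grid points.

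Next let $\rho=R_bR_{b'}$, a nontrivial rotation. A \emph{witness} is a block containing both $q$ and $\rho q$ for some $q$, or a pair of blocks containing one each. Weigh a pair by the product of its weights. By \eqref{eq:block}, the witnesses have total weight $O(1)$. If the intersection has more than $\sqrt n$ points, then $M_1$ contains $\Omega(\sqrt n)$ disjoint witnesses. Counting $5$-tuples of them shows that this has probability $O(n^{-5/2})$. There are $O(n^2)$ pairs of mirrors.
\end{poc}

\noindent\textbf{The second stage.}
Suppose that Claim~\ref{cl:sparse} holds as well. Consider a $2$-eligible block, one of its points $p$, and a point $q\in S_1$ on a short line through $p$. We have $p\ne q$, since their rows have different labels. For every such $p$ and $q$, attach their perpendicular bisector to the block as an additional vertex.

The $w_2$-load of a mirror $b$ is at most $X_b=\sum_{q\in S_1}W_2(R_bq)$. This is a sum over the blocks of $M_1$ with terms $O(1/n)$. Before conditioning on Claim~\ref{cl:sparse}, Lemma~\ref{lem:match} gives $\E X_b\ge(1-\eps)\mu(b)$ and $\E X_b^2\le(1+\eps)\mu(b)^2+o(1)$. So $\E(X_b-\mu(b))^2\le3\eps+o(1)$. As $\mu(b)\le0.9$, we get $\E(X_b\mathbf 1_{X_b>1})\lesssim\eps$. Remove all blocks attached to a mirror with $X_b>1$. The expected weight removed is $\lesssim\eps n$.

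We check that the new pairs of vertices have load $O(n^{-1/2})$. A block attached to $b$ has a point $p$ in $R_bS_1$, a set of size $O(n)$.
\begin{itemize}
\item Consider $b$ and a resource. If the resource is a line through $p$, then there are at most $\sqrt n$ choices of $p$, each of weight $O(1/n)$. Otherwise each $p$ has weight $O(n^{-2})$.
\item Consider mirrors $b,b'$ attached through distinct points $p,p'$, allowing $b=b'$. There are $O(n^{3/2})$ choices with $p,p'$ in a common row or column, each of weight $O(n^{-2})$. The other $O(n^2)$ choices have weight $O(n^{-3})$ each.
\item Distinct mirrors attached through the same point $p$ are not parallel. So there are at most $\sqrt n$ choices of $p$, each of weight $O(1/n)$.
\end{itemize}
By the second item, the blocks to which some mirror is attached twice have total weight $O(\sqrt n)$. Remove them too. Apply Lemma~\ref{lem:match} with $s=4$ to the remaining blocks and the weights $w_2$. This gives a matching $M_2$ with point set $S_2$.

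Let $S=S_1\cup S_2$, or $S=\emptyset$ if Claim~\ref{cl:labels} or Claim~\ref{cl:sparse} failed. The two stages use different rows, and each block has $20$ points. As $40\theta=\frac52(1-3\eps)$, we have $\frac52n-\E|S|\lesssim\eps n$.

\medskip\noindent\textbf{Deletion.}
Each row or column has at most three points of $S$. The pairs within rows have distinct bisectors, as do the pairs within columns. A medium line has at most one point of $S$. A short line has at most one point from each stage, and the resulting pairs have distinct bisectors. So $S$ has no four collinear points in a direction with $|v|\le T$, and no isosceles trapezoid whose bases have such a direction.

Fix at most four blocks, each assigned to a stage. They can all be chosen only if they share no resources other than short lines. In that case, Lemma~\ref{lem:match} and averaging over the labels bound the probability by $O_\eps(\prod w(e))$, since each shared short line costs a factor of at most $1/\beta$. By \eqref{eq:block}, any four given points therefore lie in $S$ with probability $O_\eps(n^{-4})$. This constant does not depend on $T$.

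For each direction $v$, the grid contains $\lesssim n^2(n/|v|)^3$ collinear quadruples in that direction. The same bound holds for isosceles trapezoids with bases parallel to $v$: choose one vertex, the lengths of the two bases, and the position of the second base along the common bisector. Summing over $|v|>T$ gives $\lesssim n^5/T$ quadruples. With Theorem~\ref{thm:HK}, the expected number of collinear or concyclic quadruples in $S$ is $O_\eps(n/T)+o(n)$. This is at most $\eps n$ when $T$ is large. Deleting one point from each quadruple gives $\frac52n-\ex_\circ([n]^2;4)\lesssim\eps n$. Since $\eps$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
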